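\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\abt}{\mathrm{ab/tor}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Dec}{Dec}

\title{Anabelian $m$-step Solvable Galois Groups\\ for which Uchida's Conjecture Fails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a number field $K$, let $G_K^{m,n}$ be the largest $m$-step solvable quotient of its absolute Galois group whose commutator subgroup is killed by $n$, where $m,n\geq 2$. We prove that for odd $n$ these groups violate the Hom-form of birational anabelian geometry: for every number field $L$, and every CM field $K$ of large enough degree which is unramified at the primes dividing $n$, there is a non-geometric surjection $G_K^{m,n}\twoheadrightarrow G_L^{m,n}$. The same groups satisfy the Isom-form: we reconstruct $K$ functorially from $G_K^{m,n}$. The surjections come from a solution of the inverse Galois problem for profinite groups whose commutator subgroup has finite odd exponent.
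\end{abstract}

\tableofcontents

\section*{Conventions}

\textbf{Groups}
\begin{itemize}
\item Subgroups of profinite groups are closed, homomorphisms and cocycles are continuous, and generation is topological.
\item For a profinite group $G$, we denote by $G^{[i]}$ the terms of its derived series, and put $G^m:=G/G^{[m]}$, $G^{\ab}:=G^1$ and $G^\infty:=G$.
\item For $2\leq m\leq\infty$ and an integer $n\geq2$, we denote by $G^{m,n}$ the quotient of $G^m$ by the subgroup generated by the $n$-th powers of the elements of $(G^m)^{[1]}$.
\item $G^{\abt}$ is the quotient of $G^{\ab}$ by the closure of its torsion subgroup.
\item Let $M$ be an abelian normal subgroup of $Q$, let $\phi:\Pi\to Q$ be a homomorphism, and let $\xi:\Pi\to M$ be a $1$-cocycle for the conjugation action. Then $\xi\phi$ denotes the homomorphism $g\mapsto\xi(g)\phi(g)$. Every homomorphism congruent to $\phi$ modulo $M$ has this form, and cohomologous cocycles give conjugate homomorphisms.
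\end{itemize}
\textbf{Fields}
\begin{itemize}
\item For a number field $K$, we denote by $G_K$ its absolute Galois group, by $K_m$ the extension with group $G_K^m$, and by $K^{\ab}=K_1$ its maximal abelian extension. The group of $e$-th roots of unity is $\mu_e$.
\item Each prime $v$ comes with a chosen prolongation to the algebraic closure, and hence with a decomposition group $G_v$. If $v$ is finite, then $I_v\subset G_v$ is the inertia group, $\varphi_v\in G_v$ is a Frobenius lift, and $Nv$ is the norm. If $v\nmid e$, then $t_v:I_v\twoheadrightarrow\mu_e$ is the tame character.
\item For a finite set $S$ of primes, $G_{K,S}$ is the largest quotient of $G_K$ unramified outside $S$.
\end{itemize}

\section{Introduction}

Birational anabelian geometry makes two predictions about the Galois groups of number fields. The Isom-form says that isomorphisms of Galois groups give isomorphisms of fields. The Hom-form says that open homomorphisms give embeddings. For absolute Galois groups the first is classical (see Chapter XII of \cite{NSW}).

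\begin{thm}[Neukirch--Uchida]
Every isomorphism $G_K\xrightarrow{\sim}G_L$ between absolute Galois groups of number fields is induced by a unique isomorphism of algebraic closures carrying $L$ onto $K$.
\end{thm}

Much smaller groups already determine the field. Karshon and Shusterman \cite{KS} treat the tame and the pro-$\ell$-by-cyclotomic quotients. For quotients of bounded derived length one has the following results, the second of which extends Hoshi's mono-anabelian reconstruction \cite{Ho}.

\begin{thm}[Sa\"idi--Tamagawa \cite{ST}; Mao--Sa\"idi \cite{MS}]\label{thm:ST}
Let $K,L$ be number fields.\par
(i) If $G_K^3\cong G_L^3$, then $K\cong L$.\par
(ii) For $m\geq3$, the extension $K_m/K$ can be reconstructed group-theoretically from $G_K^{m+9}$.
\end{thm}

The Hom-form was conjectured by Uchida \cite{Uc} in 1981, and Corato and Sa\"idi \cite{CS} proved a conditional $m$-step version. The conjecture has recently been settled, together with an unconditional $m$-step version.

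\begin{thm}[OpenAI \cite{OAI}; Mao \cite{Mao}]\label{thm:hom}
Let $K,L$ be number fields.\par
(i) Every open homomorphism $G_K\to G_L$ is induced by a unique embedding of algebraic closures carrying $L$ into $K$.\par
(ii) For $m\geq2$, every open homomorphism $G_K^{m+2}\to G_L^{m+2}$ gives a unique equivariant embedding $L_m\hookrightarrow K_m$, which carries $L$ into $K$.
\end{thm}

One may therefore ask whether the Hom-form holds for every canonical quotient that is large enough to determine the field. We show that it does not. The counterexamples are the groups $G_K^{m,n}$, which keep all of $G_K^{\ab}$ and any number of further solvable steps, but bound the exponent of those steps. For a number field $L$, put
$$
r(L):=[L:\Q]+(\text{the minimal number of generators of the class group of }L).
$$

\begin{THM}\label{T1}
Let $2\leq m\leq\infty$, let $n\geq3$ be odd, and let $L$ be any number field. Let $K$ be a CM field with $[K:\Q]\geq 2r(L)$ in which the primes dividing $n$ are unramified. Then there is a surjective homomorphism
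$$
\sigma:G_K^{m,n}\twoheadrightarrow G_L^{m,n}
$$
for which no embedding $\tau:L^{\ab}\hookrightarrow K^{\ab}$ satisfies $g\tau=\tau\sigma(g)$ for all $g\in G_K^{m,n}$.
\end{THM}

If $L\neq\Q$, one can take $K=\Q(\mu_\ell)$ with $\ell$ a large prime, and then $L$ does not embed into $K$ at all. For instance, $G_{\Q(\mu_5)}^{m,3}$ surjects onto $G_{\Q(\sqrt{-1})}^{m,3}$ for every $m$. In contrast, the Isom-form holds for these groups, even in the mono-anabelian sense.

\begin{THM}\label{T2}
Let $2\leq m\leq\infty$ and $n\geq2$, and let $G$ be a profinite group isomorphic to $G_K^{m,n}$ for a number field $K$. There is a group-theoretic construction of a field $F(G)$, functorial for isomorphisms, such that each isomorphism $G_K^{m,n}\xrightarrow{\sim}G$ determines an isomorphism $K\xrightarrow{\sim}F(G)$.
\end{THM}

We know of no earlier family of Galois groups of number fields for which the Isom-form holds and the Hom-form fails. Theorem \ref{T1} is deduced from a complete answer to the inverse Galois problem for a class of profinite groups.

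\begin{THM}\label{T3}
Let $G$ be a profinite group whose commutator subgroup is killed by an odd integer $n$. The following are equivalent.\par
(1) $G$ is the Galois group of an extension of some number field.\par
(2) $G$ is countably based and $G^{\abt}$ is finitely generated.\par
If they hold and $G^{\abt}$ is generated by $r$ elements, then $G$ is a Galois group over every CM field of degree at least $2r$ in which the primes dividing $n$ are unramified.
\end{THM}

Neukirch \cite{Neu} realised the countably based groups of finite odd exponent over $\Q$. As in the Scholz--Reichardt method, his auxiliary primes split completely in the field constructed so far. In Theorem \ref{T3} that field must contain $\Z_\ell$-extensions, and no finite prime splits completely in a cyclotomic $\Z_\ell$-extension. We use the anticyclotomic extensions instead, in which the inert primes not above $\ell$ split completely. This fact also underlies Iwasawa's examples with positive $\mu$-invariant \cite{Iw}. We then solve all the embedding problems with inert auxiliary primes only, working over the real subfield with a dihedral envelope of $G$. The device of adding primes in pairs chosen by the pigeonhole principle is taken from \cite{Neu}; see also \cite{KLR}.

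The proof of Theorem \ref{T2} is independent of the rest of the paper and does not use Theorem \ref{thm:ST}. Its local part is a form of Neukirch's Brauer group method. Its global part is a mono-anabelian counterpart of Smit's rigidity theorem for quadratic characters \cite{Sm}. Algebraic elements in a product of residue fields modulo sets of density zero also appear in Zheng's reconstruction from $L$-series \cite{Zh}. Theorem \ref{T2} implies that $G_K^2$ determines $K$, as asked in \cite{ST}, and that $m+9$ may be replaced by $m+2$ in Theorem \ref{thm:ST} (ii). Solvable variants of the Isom-form have also been studied by Tachihara and Tsujimura, whose work we have not seen.

We do not decide whether Theorem \ref{T1} holds for even $n$, or for the groups $G_K^2$ with no bound on the exponent.

\section{The Dihedral Envelope}

In this section we reduce Theorem \ref{T3} to a sequence of embedding problems with finite abelian kernels. Until Theorem \ref{thm:real} we fix the following data:
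\begin{itemize}
\item an odd integer $n$;
\item a countably based profinite group $G$ such that $n$ kills $G^{[1]}$ and $G^{\abt}$ is generated by $r$ elements;
\item a CM field $K$, unramified at the primes dividing $n$, whose maximal totally real subfield $k$ has degree at least $r$.
\end{itemize}
We put $\Gamma:=\widehat{\Z}^r$.

\begin{lem}
There are non-trivial finite cyclic groups $C_1,C_2,\dots$ and a surjection
$$
B:=\Gamma\times\prod_{i\geq1}C_i\twoheadrightarrow G^{\ab}.
$$
\end{lem}

\begin{proof}
Let $T$ be the closure of the torsion of $G^{\ab}$. Choose open subgroups $T=T_0\supset T_1\supset\cdots$ of $T$ with trivial intersection. Each coset of $T_{j+1}$ in $T_j$ is open in $T$, so it contains a torsion element. Choosing one in each coset gives a sequence of torsion elements which generates $T$ and converges to $1$. This defines a surjection $\prod_iC_i\twoheadrightarrow T$. Now send a basis of $\Gamma$ to lifts of generators of $G^{\abt}$.
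\end{proof}

\begin{defn}
Let $H:=G\times_{G^{\ab}}B$, with projection $\rho:H\twoheadrightarrow B$. We put
$$
E^+:=\{(g,g')\in H\times H:\rho(g)\rho(g')=1\},\qquad E:=E^+\rtimes\langle\kappa\rangle,
$$
where the involution $\kappa$ exchanges the two coordinates. We call $E$ the \textbf{dihedral envelope} of $G$. The map $(g,g')\mapsto\rho(g)$ gives an exact sequence
$$
1\to N\to E\xrightarrow{\ \pi\ }B\rtimes\langle\kappa\rangle\to1,
$$
in which $\kappa$ acts on $B$ by inversion and $N=G^{[1]}\times G^{[1]}$ is killed by $n$.
\end{defn}

The group $E^+$ surjects onto $G$. Our aim is to construct a surjection $G_k\twoheadrightarrow E$ carrying $G_K$ onto $E^+$. For a quotient $Q$ of a subgroup of $E$, we write $Q^+$ for the image of the elements lying in $E^+$. For $i\geq0$ we put
$$
B_{>i}:=\prod_{j>i}C_j,\qquad E^{(i)}:=\pi^{-1}\big((\Gamma\times C_1\times\dots\times C_i)\rtimes\langle\kappa\rangle\big).
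$$

\begin{defn}
A quotient $Q=E/U$ is \textbf{admissible of level $i$} if $\pi(U)=B_{>i}$ and $U\cap N$ is open in $N$.
\end{defn}

For such a quotient, the map $Q\to Q_0:=\Gamma\rtimes\langle\kappa\rangle$ has finite kernel, and the map $E^{(i)}\to Q$ is surjective with kernel $U\cap N$.

\begin{prop}\label{prop:chain}
The group $E$ is the inverse limit of a sequence $Q_0\leftarrow Q_1\leftarrow\cdots$ of admissible quotients with the following property. Let $Q'\to Q$ be a step of the sequence, let $M$ be its kernel, and let $i$ be the level of $Q'$. Then the step is of one of two types.\par
(I) $Q$ has level $i-1$. The group $M\cong C_i$ is centralised by $Q'^+$ and inverted by the other elements of $Q'$. The image of $E^{(i-1)}$ is a complement to $M$ in $Q'$. We put $h:=n|M|$.\par
(II) $Q$ has level $i$, and $M$ is a finite simple $\F_p[Q]$-module for a prime $p\mid n$. We put $h:=n$.\par
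In both cases the inverse image of $M$ in $E^{(i)}$ is killed by $h$.
\end{prop}

\begin{proof}
Choose open normal subgroups $E^+=V_0\supset V_1\supset\cdots$ of $E$ with trivial intersection, and integers $0=i_0<i_1<\cdots$ with $B_{>i_a}\subset\pi(V_a)$. For $i\geq i_a$ put $U_{a,i}:=V_a\cap\pi^{-1}(B_{>i})$. Then $E/U_{a,i}$ is admissible of level $i$, and $E/U_{0,0}=Q_0$.

We descend from $U_{a,i_a}$ to $U_{a,i_{a+1}}$ by raising $i$ one unit at a time. The group $U_{a,i}\cap N=V_a\cap N$ does not change, so these steps are of type (I).

Next, we have $U_{a,i_{a+1}}=(V_a\cap N)U_{a+1,i_{a+1}}$. The finite group $(V_a\cap N)/(V_{a+1}\cap N)$ has odd order, so it is solvable by the Feit--Thompson theorem \cite{FT}. Take a maximal chain of normal subgroups of $E$ between $V_a\cap N$ and $V_{a+1}\cap N$, and multiply it by $U_{a+1,i_{a+1}}$. This descends to $U_{a+1,i_{a+1}}$ by steps of type (II).

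The last assertion holds because the kernel of $E^{(i)}\to Q'$ lies in $N$.
\end{proof}

We say that a homomorphism from a subgroup $\Pi\subset G_k$ to $Q$ is \textbf{oriented} if the inverse image of $Q^+$ is $\Pi\cap G_K$.

\begin{lem}\label{lem:anti}
There is an oriented surjection $\phi_0:G_k\twoheadrightarrow Q_0$. For a prime $v$ of $k$ above a prime number $\ell$, the group $\phi_0(I_v)\cap\Gamma$ is pro-$\ell$. If $v$ is inert in $K$, then $\phi_0(G_v)\cap\Gamma$ is pro-$\ell$.
\end{lem}

\begin{proof}
Let $c\in G_k$ be a complex conjugation. Let $Y$ be the Galois group over $K$ of the compositum of its $\Z_\ell$-extensions. By class field theory, $Y\otimes\Q_\ell$ is the quotient of $K\otimes\Q_\ell$ by the span of the logarithms of the units. The units of $k$ have finite index in those of $K$, so this span is fixed by $c$. Hence the quotient of $Y$ by its $c$-invariants is free of rank $[k:\Q]$ over $\Z_\ell$, and $c$ acts on it by inversion. Choose a free quotient of rank $r$ for each $\ell$ and take the compositum of the corresponding fields. This gives $\phi_0$, with $c\mapsto\kappa$.

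Let $\Gamma'$ be the prime-to-$\ell$ quotient of $\Gamma$. The corresponding extension of $K$ is unramified above $\ell$, which gives the second assertion. If $v$ is inert, then the image of $G_v$ in $\Gamma'\rtimes\langle\kappa\rangle$ is generated by the image of $\varphi_v$. This element lies outside $\Gamma'$, so it has order $2$.
\end{proof}

\section{Local Liftings}

In this section we give two conditions under which a local homomorphism can be carried through all the remaining steps.

\begin{defn}
Let $Q$ be admissible of level $i$ and let $v$ be a prime of $k$. A homomorphism $G_v\to Q$ is \textbf{liftable} if it lifts to $E^{(i)}$.
\end{defn}

Since $E^{(i)}\to Q$ is surjective, a conjugate of a liftable homomorphism is liftable.

\begin{lem}\label{lem:A}
Let $Q$ be admissible and let $\lambda:G_v\to Q$ be oriented. Suppose that $v$ is real, or that $v\mid\ell$ and $\lambda(I_v)\cap Q^+$ is pro-$\ell$. Then $\lambda$ is liftable.
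\end{lem}

\begin{proof}
Let $i$ be the level of $Q$. The kernel of $E^{(i)}\to Q$ has a descending sequence of open subgroups, normal in $E^{(i)}$ and with trivial intersection, whose successive quotients are elementary abelian $p$-groups for primes $p\mid n$. It suffices to lift across one such quotient $M$ while keeping the hypothesis.

If $v$ is real, then $H^2(G_v,M)=0$ because $p$ is odd.

Suppose that $\ell\neq p$. The map $\lambda$ factors through $G_v/(I_v\cap\ker\lambda)$. This group is an extension of $\widehat{\Z}$ by a pro-$\{2,\ell\}$ group, so its $p$-cohomological dimension is at most $1$. Hence $\lambda$ has a lift factoring through the same group, and such a lift keeps the hypothesis.

Suppose that $\ell=p$. As $p$ is unramified in $K$, the group $\lambda(I_v)$ is pro-$p$ and $I_v$ acts non-trivially on $\mu_p$. Thus $\Hom_{G_v}(M,\mu_p)=0$, and $H^2(G_v,M)=0$ by local duality. Every lift maps $I_v$ to a pro-$p$ group.
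\end{proof}

The next lemma handles the auxiliary primes.

\begin{lem}\label{lem:B}
Let $Q'$, $M$, $i$ and $h$ be as in Proposition \ref{prop:chain}, and let $\epsilon=\pm1$. Let $q$ be a prime of $k$ which is inert in $K$, has residue characteristic $\ell\nmid 2h$, and satisfies $Nq\equiv\epsilon\pmod h$. Let $\lambda:G_q\to Q'$ be oriented, and assume that $\lambda(G_q)\cap Q'^+$ is pro-$\ell$ and centralises $M$. Let $x\in M$ be an element which $\lambda(\varphi_q)$ conjugates to $x^\epsilon$. Then $\xi\lambda$ is liftable for every cocycle $\xi:G_q\to\langle x\rangle$.
\end{lem}

\begin{proof}
The order of $\lambda(G_q)$ is prime to $n$. By the Schur--Zassenhaus theorem, it lifts isomorphically to a subgroup $\Delta\subset E^{(i)}$. This gives a lift $\tilde\lambda:G_q\twoheadrightarrow\Delta$ of $\lambda$. We have $\Delta=\Delta^+\rtimes\langle s\rangle$, where $\Delta^+$ is pro-$\ell$ and $s$ is an involution.

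Let $P$ be the centraliser of $\Delta^+$ in the inverse image of $M$ in $E^{(i)}$, and let $R$ be the kernel of $P\to M$. Both groups are normalised by $s$. The group $P$ is killed by $h$, and $R$ is killed by $n$. The fibre of $E^{(i)}\to Q'$ over $x$ is an inverse limit of finite $\Delta^+$-sets of cardinality prime to $\ell$, so it contains a fixed point. Thus $x$ has a lift $t_0\in P$.

We correct $t_0$ to a lift $t\in P$ of $x$ with $sts=t^\epsilon$.
\begin{itemize}
\item If $\epsilon=-1$, then $(st_0)^2\in R$. Hence $(st_0)^n$ is an involution congruent to $st_0$ modulo $R$, and we take $t:=s(st_0)^n$.
\item If $\epsilon=1$, then $w:=t_0st_0^{-1}s$ lies in $R$ and is inverted by $s$. For $u:=w^{(n+1)/2}$ we get $usu^{-1}=ws=t_0st_0^{-1}$, and we take $t:=u^{-1}t_0$.
\end{itemize}

Through $\tilde\lambda$, the group $G_q$ acts on $\langle t\rangle$ by the unramified character $\varphi_q\mapsto\epsilon$. The order $d$ of $t$ divides $h$, and $Nq\equiv\epsilon\pmod h$. So the map of $G_q$-modules $\langle t\rangle\to\langle x\rangle$ is isomorphic to the power map $\mu_d\to\mu_{d'}$ for some $d'\mid d$. By Kummer theory it is surjective on $H^1(G_q,-)$. It is also surjective on coboundaries, hence on cocycles. If $\tilde\xi$ is a cocycle lifting $\xi$, then $\tilde\xi\tilde\lambda$ lifts $\xi\lambda$.
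\end{proof}

\section{Construction of Global Cohomology Classes}

In this section we produce classes with prescribed local components, and control them at the new ramified primes.

Let $M$ be a finite $G_k$-module killed by $e$, written additively, and put $M^*:=\Hom(M,\mu_e)$. Let
$$
\langle\ ,\ \rangle_v:H^1(G_v,M)\times H^1(G_v,M^*)\to\Z/e\Z
$$
be the local duality pairing. Suppose that $q\nmid e$ is unramified in $M$. The restrictions to $I_q$ of the classes in $H^1(G_q,M)$ are the maps $\iota\circ t_q$, where $\iota:\mu_e\to M$ commutes with $\varphi_q$. The pairing of such a class with an unramified class $z$ is
$$
z(\varphi_q)\circ\iota\in\mathrm{End}(\mu_e)=\Z/e\Z,
$$
up to a universal sign which we absorb into the definition of the pairings.

We use Poitou--Tate duality in the following form.

\begin{prop}\label{prop:PT}
Let $S$ be a finite set of primes of $k$ containing the real primes, the primes dividing $e$, and the primes ramified in $M$. Let $T$ be a finite set of primes disjoint from $S$. Suppose given $y_v\in H^1(G_v,M)$ for $v\in S$, and $\varphi_q$-equivariant maps $\iota_q:\mu_e\to M$ for $q\in T$, such that
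$$
\sum_{v\in S}\langle y_v,z\rangle_v+\sum_{q\in T}z(\varphi_q)\circ\iota_q=0
$$
for every $z$ in the finite group $H^1(G_{k,S},M^*)$. Then there is a class $\xi\in H^1(G_{k,S\cup T},M)$ with $\xi|_{G_v}=y_v$ for $v\in S$ and $\xi|_{I_q}=\iota_q\circ t_q$ for $q\in T$.
\end{prop}

\begin{proof}
By Theorem 8.6.10 in \cite{NSW}, the images of $H^1(G_{k,S\cup T},M)$ and $H^1(G_{k,S\cup T},M^*)$ in the sums of the local groups over $S\cup T$ are exact annihilators of each other. At each $q\in T$ the same is true of the two unramified subgroups. So the sum of the first image and the unramified subgroups at $T$ is the annihilator of $H^1(G_{k,S},M^*)$.
\end{proof}

\begin{lem}\label{lem:delta}
Let $\Omega_0/k$ be a finite Galois extension whose ramification indices at the primes dividing $n$ are odd. Then $\Gal(\Omega_0(\mu_n)/k)$ contains a central element $\delta$ which is trivial on $\Omega_0$ and inverts $\mu_n$.
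\end{lem}

\begin{proof}
Write $n=\prod p^{a_p}$. Since these primes are unramified in $k$, we have $\Gal(k(\mu_n)/k)=\prod(\Z/p^{a_p}\Z)^\times$, and the factors are inertia groups. By hypothesis, the element $-1$ of each factor is trivial on $\Omega_0\cap k(\mu_n)$. Hence $(1,-1)$ lies in the subgroup $\Gal(\Omega_0(\mu_n)/k)$ of $\Gal(\Omega_0/k)\times(\Z/n\Z)^\times$.
\end{proof}

\begin{prop}\label{prop:pair}
Let $p$ be an odd prime, $\Omega/k$ a finite Galois extension containing $\mu_p$, and $M$ a simple $\F_p[\Gal(\Omega/k)]$-module. Assume that some central element $\delta\in\Gal(\Omega/k)$ acts trivially on $M$ and inverts $\mu_p$.\par
(i) The map $H^2(G_k,M)\to\prod_vH^2(G_v,M)$ is injective.\par
(ii) Let $s\in\Gal(\Omega/k)$, and let $\iota:\mu_p\hookrightarrow M$ commute with $s$. Let $S$ be a finite set containing the real primes, the primes above $p$, and the primes ramified in $\Omega$. Let $y_v\in H^1(G_v,M)$ for $v\in S$. Then there are two primes $q,q'\notin S$ with Frobenius $s$, and a class $\xi\in H^1(G_{k,S\cup\{q,q'\}},M)$, such that:
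\begin{itemize}
\item $\xi|_{G_v}=y_v$ for $v\in S$;
\item for $v\in\{q,q'\}$, we have $\xi|_{I_v}=\iota\circ t_v$, and $\xi|_{G_v}$ is represented by a cocycle with values in $\iota(\mu_p)$.
\end{itemize}
\end{prop}

\begin{proof}
The central element $\delta$ acts on $M^*$ by $-1$, so $H^1(\Gal(\Omega/k),M^*)=0$. Hence restriction gives an injection
\begin{equation}\label{eq:res}
H^1(G_k,M^*)\hookrightarrow\Hom(G_\Omega,M^*).
\end{equation}
By the Chebotarev density theorem, an everywhere locally trivial class in $H^1(G_k,M^*)$ is therefore zero. Assertion (i) follows by Poitou--Tate duality (Theorem 8.6.7 in \cite{NSW}).

For (ii), put $M_s:=M/(s-1)M$. If $q\notin S$ has Frobenius $s$, then evaluation at $\varphi_q$ is a well-defined map $H^1(G_q,M)\to M_s$, and it is bijective on the unramified classes. We construct inductively distinct primes $q_1,q_2,\ldots\notin S$ with Frobenius $s$, and classes $\xi_j\in H^1(G_{k,S\cup\{q_j\}},M)$. Writing $u_j:=\xi_j(\varphi_{q_j})\in M_s$, we require:\par
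(a) $\xi_j|_{G_v}=\frac12y_v$ for $v\in S$, and $\xi_j|_{I_{q_j}}=\iota\circ t_{q_j}$;\par
(b) $\xi_i(\varphi_{q_j})=\xi_j(\varphi_{q_i})=-u_i$ in $M_s$ for all $i<j$.

Suppose that this has been done for the indices less than $j$. Put $S':=S\cup\{q_1,\dots,q_{j-1}\}$ and $V:=H^1(G_{k,S'},M^*)$. Let $y'_v:=\frac12y_v$ for $v\in S$, and let $y'_{q_i}$ be the unramified class with value $-u_i$. Consider the Galois-equivariant homomorphism
$$
\Theta:G_\Omega\to\Hom(V,M^*)\times M^{j-1},\qquad g\mapsto\big((z\mapsto z(g)),\ (\xi_i(g))_{i<j}\big).
$$
The element $\delta$ acts by $-1$ on the first factor and trivially on the second. So the image of $\Theta$ is the product $W_1\times W_2$ of its two projections.

The image of $I_{q_i}$ in $M^{j-1}$ is a non-zero subgroup of the $i$-th factor. Since $M$ is simple, $W_2=M^{j-1}$. For $0\neq z\in V$, the group $z(G_\Omega)$ is a non-zero submodule of $M^*$ by \eqref{eq:res}, so it equals $M^*$. Hence $z(g)\circ\iota\neq0$ for some $g\in G_\Omega$. It follows that composition with $\iota$ maps $W_1$ onto $\Hom(V,\F_p)$.

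Fix a lift $\tilde s\in G_k$ of $s$. For $g\in G_\Omega$, each of our cocycles $z$ satisfies $z(g\tilde s)=z(g)+z(\tilde s)$. By the previous two paragraphs, we can choose $g$ so that $\varphi:=g\tilde s$ satisfies
$$
z(\varphi)\circ\iota=-\sum_{v\in S'}\langle y'_v,z\rangle_v\quad(z\in V),\qquad\xi_i(\varphi)=-u_i\ \text{in }M_s\quad(i<j).
$$
These conditions depend only on the image of $\varphi$ in the finite group $G_k/\ker\Theta$. By the Chebotarev density theorem there is a prime $q_j\notin S'$ whose Frobenius has this image. Proposition \ref{prop:PT}, applied to $S'$ and $T=\{q_j\}$, now gives $\xi_j$. This completes the induction.

As $M_s$ is finite, we have $u_i=u_j$ for some $i<j$. Put $\xi:=\xi_i+\xi_j$ and $\{q,q'\}:=\{q_i,q_j\}$. By (a), $\xi$ has the required restrictions to $G_v$ for $v\in S$, and to the two inertia groups. Let $v\in\{q,q'\}$. By (b), $\xi(\varphi_v)=0$ in $M_s$, so $\xi|_{G_v}$ is represented by a cocycle vanishing at $\varphi_v$. The group $G_v$ is generated by $I_v$ and $\varphi_v$, and it stabilises $\iota(\mu_p)$. So this cocycle takes its values in $\iota(\mu_p)$.
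\end{proof}

\section{Construction of Non-geometric Surjections}

In this section we prove Theorem \ref{T3} and then Theorem \ref{T1}.

\begin{defn}
Let $Q$ be admissible. A surjection $\phi:G_k\twoheadrightarrow Q$ lifting $\phi_0$ is \textbf{good} if $\phi|_{G_v}$ is liftable for every prime $v$, and $\phi(I_v)$ has odd (supernatural) order for every $v\mid n$.
\end{defn}

By Lemmas \ref{lem:anti} and \ref{lem:A}, the map $\phi_0$ is good.

\begin{prop}\label{prop:step}
Let $Q'\to Q$ be a step as in Proposition \ref{prop:chain}. Every good surjection $\phi:G_k\twoheadrightarrow Q$ lifts to a good surjection $G_k\twoheadrightarrow Q'$.
\end{prop}

\begin{proof}
We keep the notation $M$, $i$, $h$ of Proposition \ref{prop:chain}, and view $M$ as a $G_k$-module through $\phi$.

\smallskip
\emph{Step 1: a first lift $\phi':G_k\to Q'$.} In type (I), we compose $\phi$ with the section $Q\to Q'$ given by the image of $E^{(i-1)}$. Since $E^{(i-1)}\subset E^{(i)}$, every $\phi'|_{G_v}$ is then liftable.

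In type (II), the obstruction to lifting $\phi$ lies in $H^2(G_k,M)$. It is locally trivial because each $\phi|_{G_v}$ is liftable. Apply Lemma \ref{lem:delta} to the field cut out by the action on $M$. Proposition \ref{prop:pair} (i) then shows that the obstruction vanishes, and we choose any lift $\phi'$.

In both types, $\phi'(I_v)$ has odd order for $v\mid n$.

\smallskip
\emph{Step 2: an auxiliary field.} The kernel of $Q'\to Q_0$ is finite. Choose an open normal subgroup $J$ of $Q'$, contained in $Q'^+$, which meets this kernel trivially. Then $J$ embeds into $\Gamma$ and centralises $M$. Let $\Omega_0\supset K$ be the fixed field of $\phi'^{-1}(J)$, and put $\Omega:=\Omega_0(\mu_h)$. Let $S$ consist of the real primes, the primes dividing $2h$, and the primes ramified in $\Omega$. Fix a complex conjugation $c\in G_k$.

Let $v\notin S$ have residue characteristic $\ell$. We claim:\par
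(a) $\phi'(I_v)$ is pro-$\ell$.\par
(b) If $\varphi_v$ agrees with $c$ on $\Omega_0$, then $v$ is inert in $K$, and $\phi'(G_v)\cap Q'^+$ is pro-$\ell$ and centralises $M$.\par
\noindent Indeed, $\phi'(I_v)\subset J$. In the situation of (b), the decomposition group of $v$ in $\Omega_0/k$ is generated by $c$, so $\phi'(G_v)\cap Q'^+\subset J$. Both claims now follow from Lemma \ref{lem:anti}.

\smallskip
\emph{Step 3: the correcting class.} In type (I), put $e:=|M|$ and $\epsilon:=-1$, and choose an isomorphism $\iota:\mu_e\xrightarrow{\sim}M$. It commutes with $c$, which inverts both groups. Choose a finite Galois extension of $k$ containing $\Omega$, through whose Galois group representatives of all the classes in $H^1(G_{k,S},M^*)$ factor. Let $q,q'\notin S$ be two primes whose Frobenius in this extension is $c$. The hypothesis of Proposition \ref{prop:PT} holds with $y_v=0$, $\iota_q=\iota$ and $\iota_{q'}=-\iota$, because the two terms cancel. Let $\xi$ be the resulting class.

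In type (II), choose $0\neq x\in M$ and $\epsilon=\pm1$ with $cx=\epsilon x$, and an isomorphism $\iota:\mu_p\xrightarrow{\sim}\langle x\rangle$. Lemma \ref{lem:delta} applies to $\Omega_0$ and gives $\delta\in\Gal(\Omega/k)$. Put $s:=c$ if $\epsilon=-1$, and $s:=c\delta$ if $\epsilon=1$. Then $s$ agrees with $c$ on $\Omega_0$, acts on $\mu_h$ by $\epsilon$, and commutes with $\iota$. For $v\in S$, lift $\phi|_{G_v}$ to $E^{(i)}$ and project to $Q'$. The result is liftable and has the form $y_v\,\phi'|_{G_v}$ for a cocycle $y_v$. Let $q$, $q'$ and $\xi$ be given by Proposition \ref{prop:pair} (ii).

\smallskip
\emph{Step 4: verification.} Represent $\xi$ by a cocycle and put $\psi:=\xi\phi'$. This is a lift of $\phi$. We check that $\psi|_{G_v}$ is liftable for every $v$.
\begin{itemize}
\item For $v\in S$, it is conjugate to a liftable homomorphism by construction.
\item For $v\notin S\cup\{q,q'\}$, we have $\psi|_{I_v}=\phi'|_{I_v}$, so (a) and Lemma \ref{lem:A} apply.
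\item For $v\in\{q,q'\}$, we have $Nv\equiv\epsilon\pmod h$, and $\xi|_{G_v}$ is cohomologous to a cocycle with values in the image of $\iota$. So (b) and Lemma \ref{lem:B} apply, with $\lambda=\phi'|_{G_v}$.
\end{itemize}

For $v\mid n$, the group $\psi(I_v)$ has odd order. In type (I) it is conjugate to $\phi'(I_v)$, and in type (II) the kernel $M$ has odd order.

Finally, let $\ell$ be the residue characteristic of $q$. Choose $\tau\in I_q$ of order prime to $\ell$ which generates the tame inertia quotient. By (a), $\phi'(\tau)=1$, so $\psi(\tau)=\xi(\tau)$ generates the image of $\iota$. The group $\psi(G_k)\cap M$ is a $Q$-submodule of $M$ containing this image, so it equals $M$ in both types. Hence $\psi$ is surjective.
\end{proof}

\begin{thm}\label{thm:real}
There is an oriented surjection $G_k\twoheadrightarrow E$. In particular, $G$ is a quotient of $G_K$.
\end{thm}

\begin{proof}
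Start from $\phi_0$, apply Proposition \ref{prop:step} along the sequence of Proposition \ref{prop:chain}, and pass to the limit. The resulting map carries $G_K$ onto $E^+$, which surjects onto $G$.
\end{proof}

\begin{lem}\label{lem:gen}
For every number field $L$, the group $G_L^{\abt}$ is generated by $r(L)$ elements.
\end{lem}

\begin{proof}
By class field theory, $G_L^{\ab}$ is an extension of the class group by a quotient of $\prod_{v\nmid\infty}\mathcal O_v^\times\times\prod_{v\text{ real}}\{\pm1\}$. Modulo the closure of its torsion, this product is isomorphic to $\widehat{\Z}^{[L:\Q]}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $G$ is a quotient of $G_L$ for a number field $L$, then $G$ is countably based and $G^{\abt}$ is a quotient of $G_L^{\abt}$. So (1) implies (2) by Lemma \ref{lem:gen}. Conversely, if (2) holds, the last assertion is Theorem \ref{thm:real}. Applying it to $K=\Q(\mu_\ell)$, with $\ell$ a large prime, gives (1).
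\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{lem:gen}, Theorem \ref{thm:real} applies to $G=G_L^{m,n}$ with $r=r(L)$. Since $G^{m,n}=G$, the surjection $G_K\twoheadrightarrow G$ factors through a surjection $\sigma:G_K^{m,n}\twoheadrightarrow G_L^{m,n}$.

Suppose that $\tau:L^{\ab}\hookrightarrow K^{\ab}$ is equivariant. Then the kernel of $G_K\to G_L^{\ab}$ fixes $\tau(L^{\ab})$, and hence fixes all roots of unity. By construction, this map factors through $G_K\twoheadrightarrow E^+\twoheadrightarrow B$. So the cyclotomic character of $G_K$ factors through $B$. Conjugation by a complex conjugation of $G_k$ inverts $B$ and preserves the cyclotomic character. Hence this character has order at most $2$, which is absurd.
\end{proof}

\begin{rem}
The bound on the exponent enters through Lemma \ref{lem:B}. It makes the lifted inertia element $t$ a torsion element, so that the tame relation at $q$ reduces to a congruence on $Nq$. The oddness of $n$ is used for the involutions in that lemma, for the local duality argument in Lemma \ref{lem:A}, and in Proposition \ref{prop:pair}.
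\end{rem}

\section{Reconstruction of the Base Field}

In this section we prove Theorem \ref{T2}. Now $K$ is any number field, $n\geq2$ is any integer, and $G$ is a profinite group isomorphic to $G_K^{m,n}$. The definitions below involve only the abstract profinite group $G$. In the statements and proofs we fix an isomorphism and identify the two groups.

\begin{defn}
Put $A:=G^{\ab}$. Let $p$ be the smallest prime for which the discrete $A$-module
$$
X:=\Hom(G^{[1]},\F_p)
$$
is non-zero. For a subgroup $Z\subset A$ isomorphic to $\Z_p$, let $X_Z$ be the module of coinvariants. If $X_Z\neq0$, put
$$
D(Z):=\{a\in A: a\text{ acts on }X_Z\text{ by a scalar}\}.
$$
We denote by $\Dec(G)$ the set of minimal members of the family of these groups $D(Z)$.
\end{defn}

Thus $p$ is the smallest prime factor of $n$, and we have $A=G_K^{\ab}$ and $X=H^1(G_{K^{\ab}},\F_p)$. For a finite prime $v$ of $K$, let $D_v\subset A$ be its decomposition group. We use two facts from class field theory (see Propositions 1.1 (i) and 1.3 in \cite{ST}, with $m=1$): the group $D_v$ is isomorphic to the profinite completion of $K_v^\times$, and $D_v\cap D_w=1$ for $v\neq w$.

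\begin{prop}\label{prop:dec}
The map $v\mapsto D_v$ is a bijection from the set of finite primes of $K$ not above $p$ onto $\Dec(G)$.
\end{prop}

\begin{proof}
Let $Z\subset A$ be trivial or isomorphic to $\Z_p$, and let $\Lambda\subset K^{\ab}$ be its fixed field. Since $Z$ is a torsion-free pro-$p$ group, $\Lambda$ contains $\mu_p$ and has no real prime. Since $A/A^p$ is infinite, $p^\infty$ divides $[\Lambda:K]$.

We first compute $\Br(\Lambda)[p]$. For each finite subextension $K'$ of $\Lambda/K$ there is an exact sequence
$$
0\to\Br(K')[p]\to\bigoplus_v\bigoplus_{w\mid v}\Br(K'_w)[p]\to\F_p.
$$
We pass to the direct limit over $K'$. The last term and the archimedean terms vanish in the limit. For finite $v$, the inner sum is the space of $\F_p$-valued functions on the primes above $v$. Its transition maps are the pull-back maps multiplied by the relative local degree. So its limit is zero if $p^\infty$ divides the order of $D_v/(D_v\cap Z)$. Otherwise its limit is isomorphic, as an $A$-module, to the space $C(A/D_vZ,\F_p)$ of continuous functions.

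The pro-$p$ part of $D_v$ is finitely generated, of rank $1$ if $v\nmid p$ and of rank at least $2$ if $v\mid p$. So the second case occurs exactly when $v\nmid p$ and $D_v\cap Z\neq1$. This holds for at most one $v$, because two non-trivial subgroups of $\Z_p$ meet non-trivially. In particular, taking $Z=1$ gives $H^2(G_{K^{\ab}},\F_p)=0$.

Now let $Z\cong\Z_p$. It has cohomological dimension $1$, so the Hochschild--Serre spectral sequence gives isomorphisms of $A$-modules
$$
X_Z\cong H^1(Z,X)\cong H^2(G_\Lambda,\F_p)\cong\Br(\Lambda)[p]\otimes\mu_p^{\otimes-1}.
$$
Hence $X_Z\neq0$ if and only if $D_v\cap Z\neq1$ for some $v\nmid p$. In that case $X_Z$ is a twist of $C(A/D_vZ,\F_p)$ by a character. An element acting by a scalar on this space of functions acts trivially, because it fixes the constants. Therefore $D(Z)=D_vZ$.

Thus every $D(Z)$ contains some $D_v$ with $v\nmid p$. Each such $D_v$ equals $D(Z)$ for any $Z\cong\Z_p$ contained in it. There are no inclusions between distinct groups $D_v$, so they are exactly the minimal members.
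\end{proof}

If $v\mid\ell$, then $D_v^{\abt}\cong\widehat{\Z}\times\Z_\ell^{[K_v:\Q_\ell]}$. This justifies the next definition.

\begin{defn}
Let $\Dec^1(G)$ be the set of $D\in\Dec(G)$ such that $D^{\abt}\cong\widehat{\Z}\times\Z_\ell$ for an odd prime $\ell=\ell_D$. A subset $\Sigma\subset\Dec^1(G)$ is \textbf{null} if
$$
\sum_{D\in\Sigma}\ell_D^{-s}=o\Big(\log\frac1{s-1}\Big)\quad\text{as }s\to1^+.
$$
Let $R(G)$ be the quotient of the ring $\prod_{D\in\Dec^1(G)}\F_{\ell_D}$ by the ideal of families with null support. It is a $\Q$-algebra.

An element $a=(a_D)$ of $R(G)$ is \textbf{quadratic} if there is a character $\chi:A\to\{\pm1\}$ such that, for all $D$ outside a null set,
$$
a_D\text{ is a square in }\F_{\ell_D}\iff\chi(D)=1.
$$
Finally, we put
$$
F(G):=\{a\in R(G): a\text{ is algebraic over }\Q\text{, and }a-b\text{ is quadratic for all }b\in\Z\}.
$$
\end{defn}

By Proposition \ref{prop:dec}, $\Dec^1(G)$ is the set of primes $v\nmid2p$ of $K$ of local degree $1$ over $\Q$. This set has Dirichlet density $1$, and its null subsets are those of Dirichlet density $0$. Reduction modulo these primes embeds $K$ into $R(G)$.

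\begin{thm}[Theorem \ref{T2}]\label{thm:rec}
The image of $K$ in $R(G)$ is $F(G)$.
\end{thm}

\begin{proof}
Every $a\in K$ is algebraic. It is also quadratic, by the character of $K(\sqrt a)/K$. Hence $K\subset F(G)$.

Conversely, let $a\in F(G)$. Choose $0\neq f\in\Z[T]$ with $f(a)=0$, and let $\Omega$ be the splitting field of $f$ over $K$. Below, $b$ ranges over the integers with $f(b)\neq0$. Choose $\beta_b\in K^\times$ such that the character of $K(\sqrt{\beta_b})/K$ shows that $a-b$ is quadratic. Then for each $b$, and for $v$ outside a null set, $(a_v-b)\beta_b$ is a non-zero square modulo $v$.

Call a root $\alpha\in\Omega$ of $f$ \emph{special} if the elements $(\alpha-b)\beta_b$ lie in finitely many classes of $\Omega^\times/\Omega^{\times2}$.

We show that at most one root is special. Suppose that $\alpha\neq\alpha'$ both are. Then the elements $(\alpha-b)(\alpha'-b)$ lie in finitely many square classes, so they all have even valuation outside one finite set of primes. But $\Omega$ has infinitely many primes with completion of the form $\Q_\ell$ at which $\alpha$ and $\alpha'$ are integral and incongruent. At such a prime, any $b\equiv\alpha+\ell\pmod{\ell^2}$ gives valuation $1$. This is a contradiction.

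For a monic irreducible factor $g$ of $f$ over $K$, let $\Sigma_g$ be the set of $v\in\Dec^1(G)$ at which $g$ is integral and $g(a_v)=0$. The union of these finitely many sets has null complement. Let $\alpha$ be any root of $g$. Above all but finitely many $v\in\Sigma_g$ there is a prime $w$ of $K(\alpha)$ with $Nw=Nv$ and $\alpha\equiv a_v\pmod w$.

Suppose that $j$ of the elements $(\alpha-b)\beta_b$ are independent modulo squares in $K(\alpha)$. For $v\in\Sigma_g$ outside a null set, $w$ splits completely in the extension of degree $2^j$ generated by their square roots. So $\Sigma_g$ has upper Dirichlet density at most $2^{-j}$. It follows that if $\Sigma_g$ is not null, then every root of $g$ is special.

Hence exactly one $\Sigma_g$ is not null, and for it $g=T-\alpha$ with $\alpha\in K$. Thus $a=\alpha$ in $R(G)$.
\end{proof}

The construction of $F(G)$ involves no choices, so it is functorial for isomorphisms. This completes the proof of Theorem \ref{T2}.

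\begin{cor}
For every integer $m\geq0$, the extension $K_m/K$, with its action of $G_K^m$, can be reconstructed group-theoretically from a profinite group $\mathcal G$ isomorphic to $G_K^{m+2}$.
\end{cor}

\begin{proof}
An open subgroup $H\supset\mathcal G^{[m]}$ corresponds to a finite subextension $L$ of $K_m/K$. Since $L_2\subset K_{m+2}$, we have $H^{2,2}=G_L^{2,2}$, and $F(H^{2,2})$ is a copy of $L$.

Let $H'\subset H$ correspond to $L'\supset L$. The map $H'^{\ab}\to H^{\ab}$ induces a map $\Dec^1(H'^{2,2})\to\Dec^1(H^{2,2})$, which is the restriction of primes. It preserves $\ell_D$ and has bounded fibres. Pulling back families therefore gives a ring homomorphism $R(H^{2,2})\to R(H'^{2,2})$, which restricts to the inclusion $L\subset L'$. So $\varinjlim_HF(H^{2,2})$, with the action induced by conjugation, is equivariantly isomorphic to $K_m$.
\end{proof}

\begin{rem}
The bi-anabelian form of this corollary, for $m\geq1$, is Corollary 3.3 in \cite{Mao}. In the proof above, $F(-)$ is functorial for the maps $H'^{2,2}\to H^{2,2}$ because they carry decomposition groups of degree one onto decomposition groups. Theorem \ref{T1} shows that, for odd $n$, no reconstruction of $K$ from $G_K^{m,n}$ can be made contravariantly functorial for all surjections.
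\end{rem}

\end{document}
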